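\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\boldhead}[1]{\par\bigskip\noindent{\bfseries #1}\par\nobreak\noindent\ignorespaces}
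\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\fix}{Fix}

\title{Homomorphisms between diffeomorphism groups\\ in every dimension and regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all manifolds $M$ and $N$ and all $1\le r\le\infty$, we show that every homomorphism $\Diff^r_c(M)\to\Homeo(N)$ is weakly continuous. If it is nontrivial, then $\dim M\le\dim N$, and in the case of equality the action is obtained by lifting diffeomorphisms to covers of $M$ embedded in $N$. A nontrivial action by $C^p$ diffeomorphisms can exist only if $p\le r$. This answers Ghys' dimension question in every regularity.

To include the case $r=\dim M+1$, we prove that $\Diff^{n+1}_c(M^n)$ is simple, which is the case left open by Mather. In particular $\Diff^2_+(S^1)$ is simple. The proof uses the restricted spectral gap theorem for projective transformations.
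\end{abstract}

\section{Introduction}

Let $M$ be a connected smooth manifold of dimension $n\ge1$, and let $r$ be a positive integer or $\infty$. We write $\Diff^r_c(M)$ for the group of $C^r$ diffeomorphisms of $M$ that are isotopic to the identity through a compactly supported isotopy. Our subject is the abstract homomorphisms $\Phi\colon\Diff^r_c(M)\to\Homeo(N)$, where $N$ is a topological manifold. (Manifolds are second countable and have no boundary.) There are several familiar sources of these.

\begin{example}\label{easy}\hspace{1pt}
\begin{enumerate}[a)]
\item Given open embeddings $f_i\colon M\to N$ with disjoint images, let $g$ act by $f_igf_i^{-1}$ on $f_i(M)$ and trivially elsewhere. An action by homeomorphisms of this form is called \emph{topologically diagonal} \cite{Mann1}.
\item The action on $M$ may lift to a covering space, as it does for every cover of a closed hyperbolic surface. Such covers can replace the copies of $M$ in a).
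\item $\Diff^r_c(M)$ acts on products, configuration spaces and jet bundles of $M$.
\end{enumerate}
\end{example}

None of these constructions lowers the dimension or raises the regularity. Each is also \emph{weakly continuous}: for every compact $K\subset M$, it is continuous in the $C^r$ topology on the diffeomorphisms supported in $K$. One would like to know whether the group structure alone forces these features.

\begin{question}[Ghys \cite{Gh}]\label{ghq}
Can the diffeomorphism group of $M$ act nontrivially on a manifold of smaller dimension?
\end{question}

Ghys asked this for smooth actions of $\Diff^\infty_c(M)$, with $M$ and $N$ closed. The first answer was given by Mann \cite{Mann1}: if $r\ge3$, $p\ge2$ and $\dim N=1$, then an injective homomorphism $\Diff^r_c(M)\to\Diff^p_c(N)$ exists only when $\dim M=1$, and it is topologically diagonal. After work of Matsumoto \cite{Mat} on $C^1$ actions, Chen and Mann \cite{CM2} reached the same conclusion for all nontrivial actions by homeomorphisms of a 1-manifold, provided that $r\ne n+1$.

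For targets of higher dimension, Hurtado \cite{Hu} proved weak continuity and answered Question \ref{ghq} when both groups consist of $C^\infty$ diffeomorphisms. For $\Homeo_c(M)$ in place of $\Diff^r_c(M)$, see \cite{Mi,Mann2,CM1}. Chen and Mann \cite{CM1} also developed a structure theory for actions of $\Diff^r_c(M)$ on arbitrary manifolds. Outside Hurtado's setting they have to assume weak continuity, and they record its automatic validity as an open problem.

\boldhead{Our results}
We remove all of these restrictions on dimension, regularity and continuity. The following definition describes Example \ref{easy} b).

\begin{definition}
An action $\Phi$ of $\Diff^r_c(M)$ on $N$ is \emph{diagonal up to covers} if there is a covering map $\pi\colon N\setminus\fix(\Phi)\to M$ with $\pi\circ\Phi(g)=g\circ\pi$ for all $g$. Here $\fix(\Phi)$ is the set of global fixed points, and its complement may be disconnected.
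\end{definition}

\begin{theorem}\label{main}
Let $1\le r\le\infty$ and let $\Phi\colon\Diff^r_c(M)\to\Homeo(N)$ be a nontrivial homomorphism.
\begin{enumerate}[a)]
\item $\dim M\le\dim N$.
\item If $\dim M=\dim N$, then $\Phi$ is diagonal up to covers. If moreover $M$ is simply connected or one-dimensional, then $\Phi$ is topologically diagonal.
\item If $N$ is smooth and the image of $\Phi$ lies in $\Diff^p(N)$, where $p\in\{1,2,\dots,\infty\}$, then $p\le r$. In this case the map $\pi$ in b) is a local $C^p$ diffeomorphism.
\end{enumerate}
\end{theorem}

The inequality $p\le r$ confirms a conjecture from \cite[Section 5]{Mann2}; for one-dimensional results of this kind see \cite{CKK}. We deduce Theorem \ref{main} from a continuity theorem.

\begin{theorem}\label{cont}
For $1\le r\le\infty$, every homomorphism $\Phi\colon\Diff^r_c(M)\to\Homeo(N)$ is weakly continuous. If its image lies in $\Diff^p(N)$, it is also weakly continuous for the compact-open $C^p$ topology.
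\end{theorem}

In particular, the continuity assumption in the structure theorems of \cite{CM1} for actions on manifolds always holds.

\boldhead{The exceptional regularity}
By theorems of Epstein \cite{Ep}, Thurston \cite{Th} and Mather \cite{Ma1}, $\Diff^r_c(M)$ is simple for $r\ne n+1$. The case $r=n+1$ has remained open since then, even for the circle; see \cite{Mann1,CKK,CM1}. It cannot be bypassed here. If $\Diff^{n+1}_c(M)$ were not perfect, it would have a nontrivial homomorphism to $\Q/\Z$, and hence a discontinuous action on $S^1$ by rotations. We therefore settle it first.

\begin{theorem}\label{simple}
The group $\Diff^r_c(M)$ is simple for every $1\le r\le\infty$, including $r=\dim M+1$.
\end{theorem}

Our proof treats all finite $r$ at once and does not use Mather's theorem. Like Mather, we cut a diffeomorphism into pieces and conjugate the pieces so as to reduce its $C^r$ norm. His reduction comes from rescaling, and the gain and loss cancel exactly when $r=n+1$. Ours has two stages. Random translations make the $r$th derivative small outside a set of small measure. What remains on that set is then spread out by projective transformations, using the expansion theorem of Bourgain and Yehudayoff \cite{BY} in the general form of Boutonnet, Ioana and Salehi Golsefidy \cite{BISG}.

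\boldhead{Outline}
Section \ref{sec:spread} contains the analytic lemmas, and Section \ref{sec:perfect} proves Theorem \ref{simple}. In Section \ref{sec:comm} we use commuting subgroups to attach a finite subset of $M$ to each point of $N$; the main step is to construct paths in the closure of the image of a possibly discontinuous homomorphism. Theorem \ref{cont} is proved in Section \ref{sec:cont}, and Theorem \ref{main} in Section \ref{sec:app}. Section \ref{sec:end} discusses the hypotheses.

\section{Spreading out small sets}\label{sec:spread}

In this section and the next, $r$ is finite and $C$ denotes a constant that depends only on $n$ and $r$ and may change from line to line. Balls in $\R^n$ are closed, and $B_s$ is the ball of radius $s$ about $0$. A ball $Q$ has radius $\ell_Q$, and $tQ$ is the concentric ball of radius $t\ell_Q$. We write $|E|$ for Lebesgue measure, give tensors the Euclidean norm, and put
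$$\|v\|=\sup|D^rv|$$
for a compactly supported $C^r$ map $v\colon\R^n\to\R^n$. Fix a smooth function $\zeta\colon\R^n\to[0,1]$ supported in $B_9$ and equal to $1$ on $B_8$.

We use two classical tools; see \cite[Chapters I and VI]{St}. The first is the maximal function of a finite measure $\mu$: let $\mathcal M\mu(x)$ be the supremum of $\mu(U)/|U|$ over open balls $U\ni x$. The set $\{\mathcal M\mu>L\}$ is open and has measure at most $C\mu(\R^n)/L$.

The second is the \emph{Whitney cover} of an open set $\Omega$ of finite measure. This is a family of balls such that:
\begin{itemize}
\item the center of $Q$ is at distance $100\ell_Q$ from $\R^n\setminus\Omega$, and the balls $\frac12Q$ cover $\Omega$;
\item each ball $20Q$ meets at most $C$ of the balls $20Q'$, and these satisfy $\ell_{Q'}\le2\ell_Q$;
\item there is a smooth partition of unity $\{\phi_Q\}$ on $\Omega$ with $\supp\phi_Q\subset Q$ and $|D^j\phi_Q|\le C\ell_Q^{-j}$ for $j\le r$.
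\end{itemize}
(Among balls satisfying the distance condition, take a maximal family with the $\frac1{10}Q$ disjoint.) A \emph{Whitney family} is a finite subfamily of some Whitney cover.

\boldhead{Truncation}
The first lemma is a version of the standard Calder\'on--Zygmund decomposition of Sobolev functions. We give the proof because we need finitely many pieces, each of class $C^r$.

\begin{lemma}\label{trunc}
Let $0<\lambda\le1$ and $\eta>0$. Suppose that $\|v\|\le1$ and that $E=\{|D^rv|\ge\lambda\}$ has measure at most $\eta$. Then
$$v=v_0+\sum_{Q\in\cQ}b_Q,\qquad \|v_0\|\le C\lambda,\qquad \|b_Q\|\le C,\qquad \sum_{Q\in\cQ}|Q|\le C\eta/\lambda,$$
where $\cQ$ is a Whitney family of balls meeting $E$, and $b_Q$ is a $C^r$ map supported in $Q$.
\end{lemma}

\begin{proof}
Choose an open set $\Omega\supset E\cup\{\mathcal M1_E>\lambda\}$ with $|\Omega|\le C\eta/\lambda$, and take its Whitney cover. Since $|D^rv|\le\lambda+1_E$ and $100Q$ contains a point outside $\Omega$, the mean of $|D^rv|$ on $20Q$ is at most $C\lambda$. By the Poincar\'e inequality there is a polynomial map $P_Q$ of degree less than $r$ such that the mean of $|v-P_Q|$ on $20Q$ is at most $C\lambda\ell_Q^r$.

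If $Q'$ meets $Q$, then $Q\subset20Q'$, so the mean of $|P_{Q'}-P_Q|$ on $Q$ is at most $C\lambda\ell_Q^r$. All norms on polynomials of degree less than $r$ are equivalent, so $|D^j(P_{Q'}-P_Q)|\le C\lambda\ell_Q^{r-j}$ on $Q$. Consequently the map
$$w=\sum_{Q'}\phi_{Q'}P_{Q'}=P_Q+\sum_{Q'}\phi_{Q'}(P_{Q'}-P_Q)$$
satisfies $|D^rw|\le C\lambda$ on $\Omega$.

Put $b_Q=\phi_Q(v-P_Q)$ and $s_Q=\sup_Q|D^rv|$. If $T$ is the Taylor polynomial of $v$ of degree $r-1$ at the center of $Q$, then $|D^j(v-T)|\le Cs_Q\ell_Q^{r-j}$ on $Q$. Equivalence of norms, applied to $T-P_Q$, now gives $\|b_Q\|\le C(s_Q+\lambda)$.

Let $\cQ$ consist of the finitely many balls that meet the compact set $E$, and define $v_0$ by the formula in the statement. On $\Omega$ we have $v_0=w+\sum_{Q\notin\cQ}b_Q$, where the sum has bounded overlap and $s_Q\le\lambda$ in each term. Near a point outside $\Omega$ we have $v_0=v$ and $|D^rv|<\lambda$. Hence $\|v_0\|\le C\lambda$.
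\end{proof}

\boldhead{Expansion}
The group $\SL_{n+1}(\R)$ acts on $\R P^n\supset\R^n$. Let $J_\gamma$ be the Jacobian of $\gamma$ for the round measure, and define unitary operators on $L^2(\R P^n)$ by $U_\gamma F=J_\gamma^{1/2}\,F\circ\gamma$. The following is \cite[Corollary C]{BISG} for the dense subgroup $\SL_{n+1}(\Q)$ and the compact homogeneous space $\R P^n$. The case $n=1$ goes back to \cite{BY}.

\begin{theorem}[Restricted spectral gap]\label{gap}
For every identity neighborhood $V\subset\SL_{n+1}(\R)$ there is a finite set $T\subset V$ such that
$P=\frac1{2|T|}\sum_{\gamma\in T}(U_\gamma+U_{\gamma^{-1}})$
has norm at most $\frac12$ on the orthogonal complement of some finite dimensional subspace of $L^2(\R P^n)$.
\end{theorem}

Regard $\xi\in\mathfrak{sl}_{n+1}(\R)$ as a vector field on $\R^n$, and let $g_\xi$ be the time-one map of $\zeta\xi$. Fix a bounded neighborhood $\mathfrak u$ of $0$ so small that, for $\xi\in\mathfrak u$, the map $g_\xi$ agrees with $\exp\xi$ on $B_7$, is 2-bi-Lipschitz, and moves points by at most $1$. Put $\cE=\{g_\xi:\xi\in\mathfrak u\}$.

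\begin{corollary}\label{expand}
For every $\kappa>0$ there are a finite set $\Sigma\subset\cE$ and $\delta>0$ such that every measurable $F\subset\R^n$ with $|F|\le\delta$ satisfies
$$\big|\{x\in B_5: g(x)\in F\text{ for all }g\in\Sigma\}\big|\le\kappa|F|.$$
\end{corollary}

\begin{proof}
We may assume that $F$ lies in $B_6$, where the round and Lebesgue measures are comparable. Given $k$, apply Theorem \ref{gap} to a symmetric $V$ with $V^k\subset\exp\mathfrak u$. Then $P^k$ is the sum of an operator of norm at most $2^{-k}$ and an operator of finite rank. For fixed $\psi\in L^2$ we have $|\langle1_F,\psi\rangle|\le\|1_F\|_2\|1_F\psi\|_2$, and $\|1_F\psi\|_2\to0$ as $|F|\to0$. So $\|P^k1_F\|_2\le2^{1-k}\|1_F\|_2$ once $|F|$ is small enough.

Also, $P^k$ is a convex combination of finitely many operators $U_{\exp\xi}$ with $\xi\in\mathfrak u$. Let $\Sigma$ consist of the corresponding maps $g_\xi$. On the set in the statement $P^k1_F\ge1/C$, so this set has measure at most $C4^{-k}|F|$. Take $k$ large.
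\end{proof}

We now turn this statement about measure into a bound that holds at every point.

\begin{lemma}[Spreading]\label{spread}
For every $\lambda>0$ there are a finite set $\Sigma\subset\cE$ and $\eta>0$ with the following property. If $\cQ$ is a Whitney family of balls in $B_3$ with $\sum|Q|\le\eta$, then there are weights $a_{Q,g}\ge0$ such that
$$\sum_{g\in\Sigma}a_{Q,g}=1\ \text{ for each }Q\in\cQ,\qquad \sum_{Q,g}a_{Q,g}1_{g(20Q)}\le\lambda\ \text{ everywhere.}$$
\end{lemma}

\begin{proof}
Let $\Sigma,\delta$ be given by Corollary \ref{expand} for a small $\kappa\le1$. We may assume $\delta<|B_{1/2}|$. The sets $g(20Q)$ cut $\R^n$ into finitely many pieces. By the minimax theorem, it is therefore enough to prove that for every finitely supported probability measure $\mu$,
\begin{equation}\label{dual}
\sum_{Q\in\cQ}\nu(20Q)\le\lambda,\qquad\text{where }\nu(A)=\min_{g\in\Sigma}\mu(gA).
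\end{equation}

Take $L=C/\delta$ so that $F=\{\mathcal M\mu>L\}$ has measure at most $\delta$. The open set
$$\Omega=\{x\in\interior B_5: g(x)\in F\text{ for all }g\in\Sigma\}$$
has measure at most $\kappa\delta$. In particular every point is within $\frac12$ of its complement. If a ball $R$ contains a point $z\in\interior B_5\setminus\Omega$, then $g(z)\notin F$ for some $g\in\Sigma$, and $g(R)$ lies in the ball of radius $4\ell_R$ about $g(z)$. Thus
\begin{equation}\label{ballbound}
\nu(R)\le CL|R|\quad\text{whenever $R$ meets }\interior B_5\setminus\Omega.
\end{equation}

Take a Whitney cover $\mathcal R$ of $\Omega$. Suppose first that $Q\in\cQ$ is such that $20Q$ lies in no ball of $\mathcal R$. Its center is then either outside $\Omega$, or in $\frac12R$ for some $R\in\mathcal R$ with $\ell_R<40\ell_Q$. In both cases $5000Q$ contains a point of $\R^n\setminus\Omega$ nearest to that center, and such a point lies in $B_4$. By (\ref{ballbound}), $\nu(20Q)\le CL|Q|$. These balls contribute at most $CL\eta$ to (\ref{dual}).

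For each remaining $Q$, the ball $20Q$ lies in some $R\in\mathcal R$. Such an $R$ meets $B_3$, so (\ref{ballbound}) applies to $100R$. As the balls $20Q$ have bounded overlap,
$$\sum_{20Q\subset R}\nu(20Q)\le\min_{g\in\Sigma}\sum_{20Q\subset R}\mu(g(20Q))\le C\nu(R)\le CL|R|.$$
Summing over $R$ gives at most $CL|\Omega|\le C\kappa$. The left side of (\ref{dual}) is therefore at most $C\kappa+C\eta/\delta$. Choose $\kappa$ and then $\eta$ small enough.
\end{proof}

\section{Simplicity}\label{sec:perfect}

Let $\cD$ be the group of $C^r$ diffeomorphisms of $\R^n$ isotopic to the identity with support in $B_{10}$. For $f\in\cD$ put $\hat f=f-\id$. For maps $v$ supported in $B_{10}$, the norm $\|v\|$ controls all lower derivatives, and $\id+v\in\cD$ when $\|v\|$ is small.

\begin{lemma}\label{calc}
There is $c>0$ such that the following hold for elements of $\cD$.
\begin{enumerate}[a)]
\item If $\|\hat f\|\le c$, then $\|f^{-1}-\id\|\le C\|\hat f\|$, and $|D^r(v\circ f)-(D^rv)\circ f|\le C\|v\|\|\hat f\|$ for every $v$ supported in $B_{10}$.
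\item If $s=\sum_{i=1}^k\|\hat f_i\|\le c$ and $q_i=f_i\cdots f_1$, $q_0=\id$, then $\|\hat q_k\|\le2s$ and
$$\Big|D^r\hat q_k-\sum_{i=1}^k(D^r\hat f_i)\circ q_{i-1}\Big|\le Cs^2.$$
\item If $\|\hat f\|\le c$ and $g$ is smooth, then $\|gfg^{-1}-\id\|\le C'\|\hat f\|$, where $C'$ depends only on $n$, $r$ and a $C^{r+1}$ bound for $g^{\pm1}$ on $B_{10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part a) is the chain rule. Part b) follows from a) by induction, after decreasing $c$, since $\hat q_k=\sum\hat f_i\circ q_{i-1}$. For c), differentiate the identity
$(gfg^{-1}-\id)\circ g=\int_0^1Dg(\id+t\hat f)\,\hat f\,dt$.
\end{proof}

\boldhead{Reducing the norm}
We need to keep track of the number and size of the conjugations that we use.

\begin{definition}
A \emph{$(\Lambda,\eps)$-move} replaces a product $u_k\cdots u_1$ by $(g_ku_kg_k^{-1})\cdots(g_1u_1g_1^{-1})$, where $k\le\Lambda$, each $u_i\in\cD$ has $\|\hat u_i\|\le\Lambda\eps$, and each $g_i$ is the time-one map of a smooth vector field supported in $B_{10}$ with $C^{r+1}$ norm at most $\Lambda$.
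\end{definition}

\begin{proposition}\label{reduce}
For every $\theta>0$ there are $\Lambda$ and $\eps_0>0$ with the following property. If $0<\eps\le\eps_0$, then every $f\in\cD$ supported in $B_4$ with $\|\hat f\|\le\eps$ can be changed by three $(\Lambda,\eps)$-moves into an $f'$ supported in $B_4$ with $\|\hat f'\|\le\theta\eps$.
\end{proposition}

\begin{proof}
Fix a small $\rho\in(0,\frac14]$ and put $A=\rho^{1-r}$. We will obtain $\|\hat f'\|\le C\rho\eps$, which suffices because $C$ is independent of $\rho$. The parameters $\lambda$, $\Sigma$, $\eta$, $k$ below depend only on $n$, $r$ and $\rho$. We choose $\eps_0$ last, and so may assume throughout that $\eps$ is small in terms of them.

\medskip\noindent\textit{First move: shrinking.}
Conjugate $f$ by the time-one map of $(\log\rho)\zeta(x)x$. The result is $\id+v$, where $v(x)=\rho\hat f(x/\rho)$. The map $v$ is supported in $B_1$, with $\|v\|\le A\eps$ and $\sup|v|\le C\rho\eps$.

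\medskip\noindent\textit{Second move: averaging.}
For a large integer $k$, put $h_i=\id+\frac ikv$ and $u_i=h_ih_{i-1}^{-1}$. Then $\id+v=u_k\cdots u_1$ and $\hat u_i=\frac1kv\circ h_{i-1}^{-1}$. So $u_i$ is supported in $B_1$, and
$$\|\hat u_i\|\le2A\eps/k,\qquad\sup|\hat u_i|\le C\rho\eps/k.$$
Let $t_1,\dots,t_k$ be independent random vectors with a fixed smooth density $\phi$ supported in $B_1$. The conjugate of $u_i$ by the time-one map of $\zeta t_i$ is $w_i(x)=x+\hat u_i(x-t_i)$. Put $q_i=w_i\cdots w_1$ and
$$Y_i(x)=D^r\hat u_i(q_{i-1}(x)-t_i).$$
The conditional expectation of $Y_i(x)$ given $t_1,\dots,t_{i-1}$ is $\bar Y_i(x)=(D^r\hat u_i*\phi)(q_{i-1}(x))$. Moving the derivatives onto $\phi$ shows that $|\bar Y_i|\le C\rho\eps/k$. The differences $Y_i(x)-\bar Y_i(x)$ are orthogonal random variables, so their sum $Z(x)$ satisfies $\mathbb E|Z(x)|^2\le4A^2\eps^2/k$. We may therefore fix the $t_i$ so that $\int_{B_2}|Z|^2\le CA^2\eps^2/k$.

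The result $q=q_k$ of this move is supported in $B_2$. By Lemma \ref{calc} b), $\|\hat q\|\le4A\eps$ and $|D^r\hat q|\le|Z|+C\rho\eps+CA^2\eps^2$. For small $\eps$, Chebyshev's inequality gives a constant $C_1$, depending only on $n$ and $r$, such that
\begin{equation}\label{cheb}
\big|\{|D^r\hat q|\ge C_1\rho\eps\}\big|\le CA^2/(\rho^2k).
\end{equation}

\medskip\noindent\textit{Third move: spreading.}
Put $\lambda=C_1\rho/(4A)$, which is at most $1$ for small $\rho$, and take $\Sigma$ and $\eta$ from Lemma \ref{spread}. Apply Lemma \ref{trunc} to $\hat q/(4A\eps)$. If $k$ was chosen large enough in (\ref{cheb}), we obtain
$$\hat q=v_0+\sum_{Q\in\cQ}b_Q,\qquad\|v_0\|\le C\rho\eps,\qquad\|b_Q\|\le CA\eps,$$
with $\sum|Q|\le\eta$ and $2Q\subset B_3$ for all $Q\in\cQ$. For each pair $\beta=(Q,g)\in\cQ\times\Sigma$, let $a_\beta$ be the weight from Lemma \ref{spread}, and put
$$\ell_\beta=\ell_Q,\qquad T_\beta=g(2Q),\qquad T^*_\beta=g(20Q).$$
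The set $T_\beta$ has diameter at most $8\ell_\beta$, and its $9\ell_\beta$-neighborhood lies in $T^*_\beta$. No point lies in more than $C|\Sigma|$ of the sets $T_\beta^*$.

We intend to move the piece $a_\beta b_Q$ to $T_\beta$. The order of the pieces matters, since a piece on a large ball can displace points by much more than the radius of a small ball. We arrange for the small balls to act first.

Write $\beta\prec\beta'$ if $T_\beta$ meets $T_{\beta'}$ and $\ell_\beta\le\ell_{\beta'}/2$. In a chain $\beta_1\prec\dots\prec\beta_s$, a point of $T_{\beta_1}$ is within $8(\ell_{\beta_1}+\dots+\ell_{\beta_{i-1}})\le8\ell_{\beta_i}$ of $T_{\beta_i}$, so it lies in every $T^*_{\beta_i}$. Hence $s\le C|\Sigma|$. Define the \emph{height} of $\beta$ to be the length of the longest chain ending at $\beta$. Color $\cQ$ with $C$ colors so that balls $20Q$ of the same color are disjoint. Group the pairs $(Q,g)$ into classes having the same height, the same $g$ and the same color, and list the classes $I_1,\dots,I_J$ in order of nondecreasing height. Then $J\le C|\Sigma|^2$, and
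\begin{equation}\label{order}
\text{if }\beta\in I_j,\ \beta'\in I_{j'},\ j<j'\text{ and }T_\beta\cap T_{\beta'}\ne\emptyset,\text{ then }\ell_\beta<2\ell_{\beta'}.
\end{equation}

We now reuse the letters $h,u,w$. Put
$$V_j=\sum_{\beta=(Q,g)\in I_j}a_\beta b_Q,\qquad h_j=\id+V_1+\dots+V_j,\qquad u_j=h_jh_{j-1}^{-1}=\id+V_j\circ h_{j-1}^{-1},$$
and $u_{J+1}=\id+v_0\circ h_J^{-1}$. Then $q=u_{J+1}u_J\cdots u_1$. Let $g_j\in\Sigma$ be the map common to the class $I_j$, and define
$$w_j=g_ju_jg_j^{-1},\qquad f'=u_{J+1}w_J\cdots w_1.$$

Each $\hat h_j$ is a combination of the $b_Q$ with coefficients in $[0,1]$. By the Whitney properties, $\|\hat h_j\|\le CA\eps$, and $|\hat h_j|\le CA\eps\ell_Q^r\le\ell_Q$ on $Q$. The term of $\hat u_j$ indexed by $\beta=(Q,g_j)$ is thus supported in $2Q$, and it has norm at most $CA\eps a_\beta$. These terms have disjoint supports. Apply Lemma \ref{calc} c) to each of them; its constant is uniform over $\cE$. We find that $w_j$ is supported on the disjoint union of the sets $T_\beta$ with $\beta\in I_j$, preserves each of them, and satisfies
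\begin{equation}\label{piece}
|D^r\hat w_j|\le CA\eps a_\beta,\qquad|\hat w_j|\le CA\eps\ell_\beta\qquad\text{on }T_\beta.
\end{equation}
Also $\|\hat u_{J+1}\|\le C\rho\eps$, and $f'$ is supported in $B_4$.

Fix $x=x_0$ and put $x_j=w_j(x_{j-1})$. Let $\beta_1,\dots,\beta_s$ be, in order, the pairs $\beta$ for which $\beta\in I_j$ and $x_{j-1}\in T_\beta$ for some $j$. The point moves only at these steps, and at each of them it stays in the corresponding $T_\beta$. So consecutive sets $T_{\beta_i}$ meet, and (\ref{order}) gives $\ell_{\beta_{i'}}\le2^J\ell_{\beta_i}$ for $i'<i$. By (\ref{piece}), the distance traveled before the step belonging to $\beta_i$ is at most $CJ2^JA\eps\ell_{\beta_i}$, which is less than $\ell_{\beta_i}$ for small $\eps$. Therefore $x\in T^*_{\beta_i}$ for every $i$, and
$$\sum_{j=1}^J|D^r\hat w_j(x_{j-1})|\le CA\eps\sum_\beta a_\beta1_{T^*_\beta}(x)\le CA\eps\lambda\le C\rho\eps.$$
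Lemma \ref{calc} b) now gives $\|\hat f'\|\le C\rho\eps+C((J+1)A\eps)^2$, which is at most $C\rho\eps$ for small $\eps$.

In all three moves, the number of factors, their norms divided by $\eps$, and the norms of the vector fields are bounded in terms of $n$, $r$ and $\rho$. This provides $\Lambda$.
\end{proof}

\boldhead{Infinitely many moves at once}
Iterating Proposition \ref{reduce} uses infinitely many commutators. We combine them into finitely many by placing the successive stages on disjoint shrinking balls. This device is classical for homeomorphisms \cite{An}, and it is applied to rapidly decaying sequences of diffeomorphisms in \cite{CF}. Our conjugating maps do not decay, so we must first replace them by high roots.

Put $\sigma=2^{-r}$. By Lemma \ref{calc}, the sequences $(u_j)_{j\ge0}$ in $\cD$ with $\|\hat u_j\|=O(\sigma^j)$ form a group $\mathcal S$ under termwise composition. Let $\alpha$ be the homothety of ratio $\frac12$ about a point $z$ with $|z|=100$. The balls $\alpha^j(B_{10})$ are disjoint, and
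$$\|\alpha^ju_j\alpha^{-j}-\id\|=2^{j(r-1)}\|\hat u_j\|=O(2^{-j}).$$
So the product $\iota((u_j))=\prod_j\alpha^ju_j\alpha^{-j}$ converges in the $C^r$ topology. Its tails are $C^1$-close to the identity, so it lies in $\Diff^r_c(\R^n)$. The map $\iota$ is a homomorphism. Let $\chi$ be its composition with the projection to the abelianization of $\Diff^r_c(\R^n)$.

\begin{lemma}\label{roots}
Suppose that $\|\hat u_j\|=O(\sigma^{2j})$, and that $g_j$ is the time-one map of a smooth vector field $X_j$ supported in $B_{10}$, with the $X_j$ bounded in $C^{r+1}$. Then $(g_ju_jg_j^{-1})\in\mathcal S$ and $\chi((g_ju_jg_j^{-1}))=\chi((u_j))$.
\end{lemma}

\begin{proof}
Put $l_j=2^{rj}$ and let $h_j$ be the time-$1/l_j$ map of $X_j$. Then $\|\hat h_j\|=O(\sigma^j)$, and the maps $h_j^i$ with $|i|\le l_j$ are uniformly bounded in $C^{r+1}$. Put
$$u_{j,i}=h_j^iu_jh_j^{-i},\qquad F_j=u_{j,l_j-1}\cdots u_{j,1}u_{j,0}.$$
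By Lemma \ref{calc} b) and c), $\|\hat F_j\|=O(l_j\sigma^{2j})=O(\sigma^j)$. So $(h_j)$ and $(F_j)$ belong to $\mathcal S$. The lemma follows from the telescoping identity
$g_ju_jg_j^{-1}=h_jF_jh_j^{-1}u_jF_j^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
The case $r=\infty$ is Thurston's theorem, so let $r$ be finite. The commutator subgroup of $\Diff^r_c(M)$ is simple \cite{Ep}. Moreover $\Diff^r_c(M)$ has the \emph{fragmentation property}: it is generated by the subgroups $\Diff^r_c(U)$, as $U$ ranges over any open cover of $M$ \cite[Chapter 2]{Ba}. It is thus enough to show that $\Diff^r_c(\R^n)$ is perfect.

Apply Proposition \ref{reduce} with $\theta=\sigma^2$. The elements $f$ supported in $B_4$ with $\|\hat f\|\le\eps_0$ normally generate $\Diff^r_c(\R^n)$, as one sees by conjugating an isotopy into $B_4$ and subdividing it. Starting from such an $f=f_0$, we obtain a sequence $f_j$ with $\|\hat f_j\|\le\sigma^{2j}\eps_0$, in which $f_{j+1}$ comes from $f_j$ by three $(\Lambda,\sigma^{2j}\eps_0)$-moves.

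After inserting trivial factors, all these moves have the same number of factors. Applying Lemma \ref{roots} to each factor of each of the three moves gives $\chi((f_j)_{j\ge0})=\chi((f_{j+1})_{j\ge0})$. On the other hand,
$$\iota((f_j)_{j\ge0})=f\cdot\alpha\,\iota((f_{j+1})_{j\ge0})\,\alpha^{-1},$$
and on the ball of radius $110$ about $z$, which contains all these supports, $\alpha$ agrees with an element of $\Diff^r_c(\R^n)$. Hence $f$ is trivial in the abelianization.
\end{proof}

\section{Commuting subgroups and paths}\label{sec:comm}

From now on $1\le r\le\infty$, $G=\Diff^r_c(M)$, $m=\dim N$, and $\Phi\colon G\to\Homeo(N)$ is an arbitrary homomorphism. Our convention is $[a,b]=aba^{-1}b^{-1}$.

For $U\subset M$ open, let $G_U=\Diff^r_c(U)$. For $K\subset M$ compact, let $G_K$ be the identity component of the group of $C^r$ diffeomorphisms supported in $K$. It is open in that group, and it is Polish and locally path connected.

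Fix a Riemannian metric on $M$. An element $g\in G_K$ near the identity has the form $\exp\circ\,v$ for a small vector field $v$. Given a smooth function $\psi\colon M\to[0,1]$, put $g^\psi=\exp\circ(\psi v)$. This map is supported in $\supp g\cap\supp\psi$, agrees with $g$ where $\psi=1$, and tends to the identity as $g$ does.

\begin{fact}[Fine fragmentation]\label{frag}
Let $\gamma$ be a path in $G_K$ from $1$ to $a$. Given $\delta>0$, a neighborhood $\cW$ of $1$ and a neighborhood $\cO$ of the image of $\gamma$, we can write $a=e_1\cdots e_k$ so that all partial products $e_1\cdots e_i$ lie in $\cO$, and each $e_i$ is joined to $1$ by a path in $\cW$ supported in a compact subset of $K$ of diameter at most $\delta$.
\end{fact}

Indeed, take a finite partition of unity $\{\phi_j\}$ near $K$ with small supports, and put $\psi_j=\phi_1+\dots+\phi_j$. Subdivide $\gamma$ finely, and split each increment $g$ into the factors $(g^{\psi_{j-1}})^{-1}g^{\psi_j}$. Replacing $v$ by $tv$ gives the required paths.

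Let $d_0$ be a metric on the one-point compactification of $N$. Then
$$d(f,h)=\sup_yd_0(fy,hy)+\sup_yd_0(f^{-1}y,h^{-1}y)$$
is a bounded, complete, separable metric for the compact-open topology on $\Homeo(N)$. For $g\in G$ put $\tau(g)=\sup_yd_0(\Phi(g)y,y)$. The function $\tau$ is subadditive, $\tau(g^{-1})=\tau(g)$, and
\begin{equation}\label{metric}
d(\Phi(u),\Phi(us))=\tau(usu^{-1})+\tau(s).
\end{equation}

\boldhead{Small commutators}
The next lemma and its corollary adapt the diagonal argument and commutator trick of Rosendal \cite{Ro} and Mann \cite{Mann2}, which Chen and Mann \cite{CM2} applied to countable index subgroups of $G$.

\begin{lemma}\label{full}
Let $\eps>0$ and let $O$ be a neighborhood of $x\in M$. There are disjoint compact sets $S_0,S_1,S_2\subset O$ with $x\in\interior S_0$, and an identity neighborhood $\cU\subset G_{S_0}$, such that for each $a\in\cU$ and $i\in\{1,2\}$ there is $a_i\in G_{S_i}$ with $\tau(aa_i)<\eps$.
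\end{lemma}

\begin{proof}
Put $W=\{\tau<\eps/6\}$. Since $\Phi(G)$ is separable, $G$ is covered by countably many translates $g_1W,g_2W,\dots$. Call a closed ball $A\subset M$ \emph{good} if there is an identity neighborhood in $G_A$ which is contained in $G_{A'}W^2G_{A'}$ for every closed ball $A'\subset A$.

Every closed ball $A_1$ contains a good ball. Suppose not. Fix a complete metric on $G_{A_1}$ and put $u_1=1$. Given $A_k$ and $u_k$, there are a closed ball $A_{k+1}\subset A_k$ and an element $a\in G_{A_k}\setminus G_{A_{k+1}}W^2G_{A_{k+1}}$ with $u_ka$ within $2^{-k}$ of $u_k$. The cosets $u_kG_{A_{k+1}}$ and $u_kaG_{A_{k+1}}$ cannot both meet $g_kW$. Choose $u_{k+1}\in\{u_k,u_ka\}$ so that $u_{k+1}G_{A_{k+1}}$ misses $g_kW$. The cosets $u_kG_{A_k}$ are closed and nested, so $\lim u_k$ lies in all of them. It then lies in no $g_kW$, a contradiction.

Take a closed ball $K\subset O$ with $x$ in its interior. By Baire's theorem some $g_kW\cap G_K$ is somewhere dense in $G_K$, so $W^2\cap G_K$ is dense in an identity neighborhood. The interiors of the good balls in $K$ have dense union in $K$. Hence some $w\in W^2\cap G_K$ sends $x$ into the interior of a good ball $A\subset K$.

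Choose disjoint closed balls $D_0,D_1,D_2\subset A$ with $w(x)\in\interior D_0$. If $b\in G_{D_0}$ is close to the identity and $i\in\{1,2\}$, then $b\in G_{D_i}W^2G_{D_i}$. As $b$ commutes with $G_{D_i}$, we have $bb_i\in W^2$ for some $b_i\in G_{D_i}$. Now put $S_i=w^{-1}(D_i)$ and conjugate by $w$, noting that $w^{-1}W^2w\subset W^6$.
\end{proof}

\begin{corollary}\label{smallcomm}
For every compact $K\subset M$ and $\eps>0$ there are $\delta>0$ and an identity neighborhood $\cV\subset G_K$ such that $\tau([a,b])<\eps$ whenever $a,b\in\cV$ are supported in a common set of diameter at most $\delta$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{full} with $\eps/4$. For $a,b\in\cU$ we have $[a,b]=[aa_1,bb_2]$, so $\tau([a,b])<\eps$. Cover $K$ by finitely many of the sets $\interior S_0$, and take $\delta$ smaller than a Lebesgue number of this cover.
\end{proof}

\boldhead{Paths}
We do not yet know that $\Phi$ takes isotopies to paths. Nevertheless, repeated subdivision of a commutator produces a path in the closure of the image.

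\begin{proposition}\label{paths}
If $K$ is compact and $a,b\in G_K$, then $\Phi([a,b])$ is joined to the identity by a path in $\overline{\Phi(G_K)}$.
\end{proposition}

\begin{proof}
For $\cU\subset G_K$, let $\mathcal C(\cU)$ be the set of products of two commutators of elements of $\cU^7$. Call a pair $(u,u')$ in $G_K$ an \emph{$\eps$-link} if there are a compact set $S\subset K$ and a symmetric, connected, open identity neighborhood $\cU\subset G_S$ such that
$$u'=u[a,b]\ \text{ for some }a,b\in\cU,\qquad d(\Phi(u),\Phi(us))\le\eps\ \text{ for all }s\in\mathcal C(\cU).$$
Taking $S=\emptyset$ shows that $(u,u)$ is always an $\eps$-link.

\medskip\noindent\textit{Claim.} Let $(u,u')$ be an $\eps$-link and let $\eps'>0$. Then $u$ is joined to $u'$ by a finite chain of $\eps'$-links, each of whose vertices $u''$ satisfies $d(\Phi(u),\Phi(u''))\le\eps$.

\medskip
Let $S,\cU,a,b$ be as in the definition. Choose paths $\gamma_a,\gamma_b$ in $\cU$ from $1$ to $a$ and to $b$. Fact \ref{frag}, applied in $G_S$, gives factorizations $a=e_1\cdots e_k$ and $b=f_1\cdots f_l$ whose factors and partial products $a_i,b_j$ lie in $\cU$. We will say below how fine they must be. For $0\le i<k$ and $0\le j\le l$, put
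$$c_i=ba_ib^{-1},\qquad g_{ij}=c_ib_j,\qquad u_{ij}=u\,[a_i,b]\,c_i[e_{i+1},b_j]c_i^{-1}.$$
Direct calculation gives
$$u_{i0}=u[a_i,b],\qquad u_{il}=u[a_{i+1},b],\qquad u_{i,j+1}=u_{ij}\,g_{ij}[e_{i+1},f_{j+1}]g_{ij}^{-1}.$$
In lexicographic order, the $u_{ij}$ thus form a chain from $u$ to $u'$. They lie in $u\,\mathcal C(\cU)$, so they satisfy the required distance bound. It remains to make each step an $\eps'$-link.

Take $\delta$ and $\cV$ from Corollary \ref{smallcomm} for $\eps'/4$. The set
$$Z=\{1\}\cup\{u[\gamma_a(s),b]\}_{s}\cup\{b\gamma_a(s)b^{-1}\gamma_b(t)\}_{s,t}$$
is compact and does not depend on the factorizations. So there are a neighborhood $\cO$ of $Z$ in $G_K$, a constant $L\ge1$, and symmetric open identity neighborhoods $\cV',\cW\subset G_K$ such that every $g\in\cO$ is $L$-Lipschitz and satisfies
$$g(\cV')^7g^{-1}\subset\cV,\qquad g\cW g^{-1}\subset\cV'.$$
Choose the factorizations so fine that all $u_{ij}$ and $g_{ij}$ lie in $\cO$, and that each factor is joined to $1$ by a path in $\cW$ supported in a compact set of diameter at most $\delta/(2L^2)$.

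If the two compact sets belonging to $e_{i+1}$ and $f_{j+1}$ are disjoint, then $u_{i,j+1}=u_{ij}$. Otherwise, let $S'$ be the image of their union under $g_{ij}$, and let $\cU'$ be the component of $1$ in $\cV'\cap G_{S'}$. This contains the conjugates of $e_{i+1}$ and $f_{j+1}$ by $g_{ij}$. The elements of $(\cU')^7$ and their conjugates by $u_{ij}$ lie in $\cV$. They are supported in $S'$ and $u_{ij}(S')$ respectively, and both sets have diameter at most $\delta$. Hence $\tau(s)+\tau(u_{ij}su_{ij}^{-1})<\eps'$ for all $s\in\mathcal C(\cU')$. By (\ref{metric}), this proves the claim.

\medskip
Now let $a,b\in G_K$. Since $d$ is bounded, $(1,[a,b])$ is an $\eps_0$-link for some $\eps_0$, with $\cU=G_K$. Apply the claim repeatedly, with $\eps_k=2^{-k}\eps_0$ at stage $k$, and subdivide $[0,1]$ accordingly. Assigning to each half-open interval the image of the first vertex of its link, and to the point $1$ the value $\Phi([a,b])$, we get step functions $P_k\colon[0,1]\to\Phi(G_K)$. The jumps of $P_k$ have size at most $\eps_k$, and $d(P_k,P_{k+1})\le\eps_k$ everywhere. As $d$ is complete, the $P_k$ converge uniformly to a continuous path from the identity to $\Phi([a,b])$.
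\end{proof}

\boldhead{From points of $N$ to finite subsets of $M$}
We can now count dimensions. The argument is modeled on the one used by Chen and Mann \cite[Section 2]{CM1} for continuous actions, with Proposition \ref{paths} taking the place of continuity. An \emph{open ball} in $M$ means an open set diffeomorphic to $\R^n$.

\begin{proposition}\label{balls}
Let $y\in N$ and let $U_0,\dots,U_m$ be disjoint open balls in $M$. Then some $\Phi(G_{U_i})$ fixes $y$.
\end{proposition}

\begin{proof}
The groups $H_i=\overline{\Phi(G_{U_i})}$ commute with one another. We first show that some index $i$ has the following property:
\begin{equation}\label{comp}
\text{for each }g\in G_{U_i}\text{ there is }h\in\prod_{j\ne i}H_j\text{ such that }\Phi(g)h\text{ fixes }y.
\end{equation}
Otherwise, choose a counterexample $g_i$ for every $i$. By Theorem \ref{simple}, $g_i$ is a product of commutators in $G_{U_i}$. So Proposition \ref{paths} gives a path $P_i$ in $H_i$ from the identity to $\Phi(g_i)$. Consider the continuous map
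$$[0,1]^{m+1}\to N,\qquad(t_0,\dots,t_m)\mapsto P_0(t_0)\cdots P_m(t_m)\,y.$$
By the choice of $g_i$, the faces $t_i=0$ and $t_i=1$ have disjoint images. Since $N$ has covering dimension $m$, the image of the cube has a finite open cover of multiplicity at most $m+1$, no member of which meets the images of two opposite faces. Pulling this cover back contradicts Lebesgue's covering theorem. This proves (\ref{comp}) for some $i$.

Apply the same argument to $m+1$ disjoint open balls inside $U_i$. We obtain a ball $U'\subset U_i$ such that, for each $b\in G_{U'}$, some $\Phi(b)h'$ fixes $y$, where $h'\in H_i$ commutes with $\Phi(G_{U'})$. Take noncommuting $a,b\in G_{U'}$, and choose $h$ for $a$ as in (\ref{comp}). Then
$$\Phi([a,b])=[\Phi(a)h,\Phi(b)h']$$
fixes $y$. So the stabilizer of $y$ in $G_{U_i}$ is nontrivial. It is normal by (\ref{comp}), because conjugation by $\Phi(g)$ and by $\Phi(g)h$ agree on $H_i$. By Theorem \ref{simple} it is all of $G_{U_i}$.
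\end{proof}

For $y\in N$, let $X(y)$ be the set of $x\in M$ having no open neighborhood $U$ for which $\Phi(G_U)$ fixes $y$. Proposition \ref{balls}, the fragmentation property and the definition give, respectively, the three assertions below.

\begin{corollary}\label{finite}
The set $X(y)$ has at most $m$ points, the group $\Phi(G_{M\setminus X(y)})$ fixes $y$, and $X(\Phi(g)y)=g(X(y))$ for all $g\in G$.
\end{corollary}

\section{Proof of Theorem \ref{cont}}\label{sec:cont}

Fix a compact set $K\subset M$. We first show that each orbit map $g\mapsto\Phi(g)y$ is continuous on $G_K$. It is enough to do so at the identity.

Let $\eps>0$. Choose disjoint neighborhoods of the points $x\in X(y)$, and apply Lemma \ref{full} in each to obtain sets $S_0^x$ and $S_1^x$. Let $\psi_x$ be a smooth cutoff function supported in $S_0^x$ and equal to $1$ near $x$. For $g\in G_K$ close enough to the identity, put $a_x=g^{\psi_x}$. The lemma provides $a_x'\in G_{S_1^x}$ with $\tau(a_xa_x')<\eps$.

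The element $(\prod_xa_x)^{-1}g$ is close to the identity and is supported in a fixed compact set disjoint from $X(y)$. So it belongs to $G_{M\setminus X(y)}$, as does each $a_x'$. By Corollary \ref{finite}, and since the $a_x$ and $a'_x$ all commute,
$$\Phi(g)y=\Phi\Big(\prod_xa_x\Big)y=\Phi\Big(\prod_xa_xa_x'\Big)y.$$
This point is within $m\eps$ of $y$, which proves continuity of the orbit map.

Now let $H$ be either $\Homeo(N)$ or $\Diff^p(N)$, as in the theorem. It is a Polish group. Evaluation on a countable dense set is a continuous injection $H\to N^{\mathbb N}$, and hence a Borel isomorphism onto its image by the Lusin--Souslin theorem \cite[\S15.A]{Ke}. Its composition with $\Phi|_{G_K}$ is continuous, so $\Phi|_{G_K}$ is Borel. A Borel homomorphism between Polish groups is continuous \cite[Theorem 9.10]{Ke}. \qed

\section{Application: dimension and regularity}\label{sec:app}

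We now prove Theorem \ref{main}. With continuity available, parts a) and b) are obtained much as in \cite{Hu,CM1}; the sets $X(y)$ make the proofs short. Note that $X(y)=\emptyset$ exactly when $y\in\fix(\Phi)$.

In a chart centered at a point of $M$, let $\varphi_i^t$ be the flow of a compactly supported smooth vector field equal to $\partial_i$ near $0$, and put $T_x=\varphi_1^{x_1}\cdots\varphi_n^{x_n}$. For small $x$, this is translation by $x$ near $0$.

\medskip\noindent\textit{Dimension.}
Since $\Phi$ is nontrivial, some $X(y)$ is nonempty. Take a chart that meets $X(y)$ only at its center. The map
$$s_y(x)=\Phi(T_x)y,$$
defined on a small open ball $B$ about $0$, is continuous by Theorem \ref{cont}. It is injective, because $x$ is the only point of $X(s_y(x))$ in the chart. By invariance of domain, $n\le m$.

\medskip\noindent\textit{Equal dimensions.}
Moving all the points of $X(y)$ independently in the same way shows that $n|X(y)|\le m$. If $n=m$, we can therefore define $\pi\colon N\setminus\fix(\Phi)\to M$ by $X(y)=\{\pi(y)\}$. This map is equivariant, and it is surjective since $G$ is transitive on $M$.

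In any chart, the maps $s_y\colon B\to N$ with $y\in\pi^{-1}(0)$ are continuous sections of $\pi$, and hence open embeddings. Their images partition $\pi^{-1}(B)$, since $\Phi(T_x)$ maps $\pi^{-1}(0)$ bijectively onto $\pi^{-1}(x)$. Thus $\pi$ is a covering map.

If $M$ is simply connected, the covering is trivial. It is also trivial if $M=S^1$, because the orbit of any $y$ under the loop of rotations is a closed lift of a generator of $\pi_1(S^1)$. In both cases $\Phi$ is topologically diagonal.

\medskip\noindent\textit{Regularity of $\pi$.}
Suppose from now on that the image of $\Phi$ lies in $\Diff^p(N)$. A continuous action of $\R$ by $C^p$ diffeomorphisms is $C^p$ as a map $\R\times N\to N$ \cite[Chapter V]{MZ}. By Theorem \ref{cont}, this applies to the image of each compactly supported smooth flow. In particular $s_y$ is $C^p$.

If $n=m$, then $s_y(x+x')=\Phi(T_x)s_y(x')$ for small $x$ and $x'$, as both sides are lifts of $x+x'$ close to $y$. So $s_y$ has constant rank near $0$. Being injective, it has rank $n$, and $\pi$ is a local $C^p$ diffeomorphism.

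\medskip\noindent\textit{The inequality $p\le r$.}
Let $m$ be arbitrary again, and assume that $r$ is finite. Take $y$ with $X(y)\ne\emptyset$, and a closed coordinate ball $K$ meeting $X(y)$ only at its center $0$. We take the flows $\varphi_i^t$ to be supported in $K$.

Suppose that $\id+v\in G_K$ is close to the identity and that $v$ has zero $r$-jet at $0$. Then $\id+v$ is the $C^r$ limit, as $\delta\to0$, of the maps $x\mapsto x+(1-\zeta(x/\delta))v(x)$. For small $\delta$, straight-line isotopies show that these lie in $G_{M\setminus X(y)}$. By continuity, $\Phi(\id+v)$ fixes $y$. It follows that, for $g\in G_K$ near the identity,
$$\Phi(g)y=F(j^r_0g),$$
where $F$ is a map defined on a neighborhood $J$ of $j_0^r\id$ in the space of $r$-jets at $0$ of maps $\R^n\to\R^n$.

Choose smooth vector fields supported in $K$ whose $r$-jets at $0$ form a basis of that space. Let $e(t)$ be the composition of their flows for the times $t=(t_1,t_2,\dots)$. Then $t\mapsto j^r_0e(t)$ is a local diffeomorphism at $0$, and $\Phi(e(t))y$ is $C^p$ in $t$. So $F$ is $C^p$ near $j_0^r\id$. The identity $F(e(t)\circ j)=\Phi(e(t))F(j)$ shows that it has constant rank there. After shrinking $J$, the image $Z=F(J)$ is thus a $C^p$ submanifold of $N$, and $F$ has a $C^p$ right inverse $Z\to J$.

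The target of a jet $j\in J$ is determined by $F(j)$, being the unique point of $X(F(j))\cap K$. Composing the right inverse with the target map therefore gives a $C^p$ map $\varpi\colon Z\to\R^n$ with $\varpi(F(j^r_0g))=g(0)$. For $g\in G_K$ near the identity and $x$ near $0$, the point $\Phi(g)s_y(x)=F(j^r_0(gT_x))$ lies in $Z$, and
$$g(x)=\varpi\big(\Phi(g)\,s_y(x)\big).$$
Hence every $C^r$ diffeomorphism in $G_K$ close to the identity is of class $C^p$ near $0$. This forces $p\le r$, and completes the proof of Theorem \ref{main}. \qed

\section{Other targets and other regularities}\label{sec:end}

We close with two comments on the hypotheses.

\boldhead{Other regularities}
The theorems do not extend to every class of diffeomorphisms. Mather \cite{Ma3} constructed a nontrivial homomorphism to $\R$ from the group of compactly supported diffeomorphisms of the line whose derivative has bounded variation. Composing it with a flow gives an action on the line that is not topologically diagonal.

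\boldhead{Other targets}
For actions by homeomorphisms, Sections \ref{sec:comm} and \ref{sec:cont} use only that $N$ is locally compact, separable, metrizable and of finite covering dimension, with $\Homeo(N)$ topologized by the metric $d$. So Theorem \ref{cont} holds for all such spaces. Finite dimension is essential to our proof of Proposition \ref{balls}, and we do not settle the following more general problem.

\begin{question}[Mann \cite{Mann2}]
For $M$ closed, is every homomorphism from $\Diff^r_c(M)$ to a separable topological group continuous?
\end{question}

\end{document}
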